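\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbf R}}
\def\Ex{\mathbf{E}}
\def\PP{\mathbf{P}}
\def\HS{\mathfrak{S}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cG{\mathcal{G}}
\def\cU{\mathcal{U}}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Scattering solutions of the KP-I equation realized in Wiener space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the solutions of the KP-I equation which scatter in the critical space $\dot H^{-1/2,0}(\R^2)$ correspond one-to-one to the exponentially integrable generalized stochastic areas of a planar Brownian motion. Every linear wave in this space, of any size, is the asymptotic state of exactly one solution. The norms of the incoming and outgoing states are given by two relative entropies.
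\end{abstract}

\section{Introduction}
We first recall the scattering problem for the KP-I equation. We then review the known links between tau functions and Wiener integrals, and describe our results.

\subsection{The KP-I equation, tau functions, and scattering}\label{intro}
Let $\tau$ be a tau function of the KP hierarchy and put $(x_1,x_2,x_3)=(x,iy,t)$. Then $u=2\partial_x^2\log\tau$ solves the {\em KP-I equation}
\begin{equation}\label{KP}
\big(4u_t-u_{xxx}-3(u^2)_x\big)_x+3u_{yy}=0 .
\end{equation}
Its linear part is solved by the group $e^{tL}$ with Fourier multiplier $e^{-it\omega}$, where $\omega(\xi,\eta)=\xi^3/4+3\eta^2/(4\xi)$. The scaling $\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)$ preserves the norm of the real Hilbert space
\[
\cX=\dot H^{-1/2,0}(\R^2),\qquad \|u\|_\cX^2=\iint|\xi|^{-1}|\hat u(\xi,\eta)|^2\,d\xi\,d\eta ,
\]
which is therefore called {\em critical}. All Fourier transforms are unitary.

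We call $u\in C(I;\cX)$ a {\em regular solution} on an interval $I$ if there is a real function $w$ such that
\begin{equation}\label{KPw}
4u_t=u_{xxx}+6uu_x-3w_y,\qquad w_x=u_y ,
\end{equation}
and such that, on compact time intervals, $u$, $w$ and all their $(x,y)$-derivatives are continuous and bounded, and $|u|+|u_x|+|w|\to0$ uniformly as $|y|\to\infty$. This covers the classical solutions with $\partial_x^{-1}u\in C(I;H^\infty)$. By a {\em solution} we mean a curve in $\cX$ which is, locally in time, a uniform limit of regular solutions. It {\em scatters} as $t\to\pm\infty$ if, for some $u_\pm\in\cX$,
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-e^{tL}u_\pm\|_\cX=0 .
\end{equation}
Not every solution scatters, since (\ref{KP}) has localized travelling waves, the lumps. The scattering problem asks which solutions scatter, which states $u_\pm$ occur, and how $u_+$ depends on $u_-$.

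The inverse scattering method for (\ref{KP}) rests on the Schr\"odinger equation
\begin{equation}\label{Sch}
i\psi_y+\psi_{xx}+u\psi=0 ,
\end{equation}
see Zakharov and Shabat \cite{ZS} and Manakov \cite{Man}. Zhou \cite{Zhou} gave a rigorous theory based on triangular factorization of operators, under integrability and smallness conditions on the potential in the direct problem. Large time asymptotics were derived formally by Manakov, Santini and Takhtajan \cite{MST}, and the formal scattering operator was studied by Zakharov and Schulman \cite{ZSch}. Rigorous asymptotics for small localized data are due to Hayashi and Naumkin \cite{HN}, Harrop-Griffiths, Ifrim and Tataru \cite{HIT}, and Donmazov, Liu and Perry \cite{DLP}. The Cauchy problem is globally well posed in the energy space \cite{IKT} and locally well posed in $H^{s,0}$ for $s>1/2$ \cite{Guo,KSS}.

More is known for related equations without lumps. For KP-II, small data scatter in $\cX$ \cite{HHK}, and Chen \cite{Chen} proved that large localized data scatter in $L^2$, with $u_+=u_-$. For the defocusing Davey--Stewartson II equation, Nachman, Regev and Tataru \cite{NRT} treated the whole critical space by a nonlinear Plancherel theorem.

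\subsection{Wiener integrals and tau functions}
Kotani identified the limits of reflectionless potentials with a class of Gaussian processes, through Laplace transforms of quadratic functionals; see Ikeda and Taniguchi \cite{IT}, who realized the KdV solitons by Ornstein--Uhlenbeck processes. Aihara, Akahori, Fujii and Nitta \cite{AAFN} obtained KP solitons from a generalization of L\'evy's area formula. They observed that one planar Brownian motion suffices, and suggested that it should carry the whole of Sato's theory. Thieullen and Vigot \cite{TV} wrote the Fredholm tau functions of \cite{PS} as Wiener integrals. These KP results produce solutions from Wiener functionals, but they do not identify the class of solutions so obtained, as Kotani's correspondence does for KdV.

We identify this class for KP-I and use it to answer the three questions above, with no assumption of smallness or localization. To each generalized stochastic area $Q$ with $\Ex[e^{-Q}]<\infty$ we attach a Gaussian measure $\mu$ equivalent to the Wiener measure $\PP$ and, by a Wiener integral, a global solution (Theorem \ref{thmA}). We prove the following.
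\begin{enumerate}
\item This construction is a bijection onto the solutions which scatter as $t\to+\infty$, and also onto those which scatter as $t\to-\infty$ (Theorem \ref{thmD}). Their initial values form an open set, described in terms of (\ref{Sch}) in Theorem \ref{thmB}.
\item Each element of $\cX$ occurs exactly once as $u_+$ and exactly once as $u_-$. These states are given explicitly by conditional covariances of $\mu$, and
\[
\|u_+\|_\cX^2=4\,H(\mu\,|\,\PP),\qquad \|u_-\|_\cX^2=4\,H(\PP\,|\,\mu),
\]
where $H$ is the relative entropy (Theorem \ref{thmD}).
\item The scattering operator $u_-\mapsto u_+$ is an analytic diffeomorphism of all of $\cX$. It can amplify the squared norm exponentially, and we find the sharp bound (Corollary \ref{corE}).
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{area} defines the solution attached to a stochastic area, and section \ref{est} proves the estimate on which the rest depends. Section \ref{param} characterizes the initial values. Section \ref{partial} treats conditional covariances and entropy. Section \ref{real} solves the scattering problem.

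\section{Generalized stochastic areas and tau functions}\label{area}
Let $\HS$ be the space of Hilbert--Schmidt operators on $L^2(\R)$, with norm $\|\cdot\|_2$. We write $A(s,s')$ for the kernel of $A$, $\hat A(k,k')$ for its kernel in the Fourier variable, and $f\otimes\bar g$ for the operator with kernel $f(s)\overline{g(s')}$. Let $X$ be multiplication by $s$, let $D=-i\,d/ds$, and let $\chi_x$ be multiplication by $1_{(-\infty,x)}$. Put $\cD=\{f:\hat f\in C_c^\infty\}$. A finite sum of operators $f\otimes\bar g$ with $f,g\in\cD$ is called {\em elementary}. Every $A\in\HS$ is a limit of elementary compressions of $A$.

Let $(Z^1,Z^2)$ be a planar Brownian motion indexed by $\R$, with law $\PP$. Put $Z=(Z^1+iZ^2)/\sqrt2$, and let $\mathcal F_x$ be generated by the increments before time $x$. For a Hermitian $F=\sum c_j\varphi_j\otimes\bar\varphi_j\in\HS$, with $(\varphi_j)$ an orthonormal basis, set
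\[
Q_F=\iint F(s,s')\,d\bar Z_s\,dZ_{s'}=\sum_jc_j(|\zeta_j|^2-1),\qquad \zeta_j=\int\bar\varphi_j\,dZ .
\]
These are the real elements of the second Wiener chaos which are invariant under rotations of the plane. We call them {\em generalized stochastic areas}; L\'evy's area is the example in Remark \ref{levy}. The $|\zeta_j|^2$ are independent standard exponential variables. Hence
\begin{equation}\label{areaf}
\Ex[e^{-Q_F}]=\prod_j\frac{e^{c_j}}{1+c_j}={\det}_2(1+F)^{-1}
\end{equation}
if all $c_j>-1$, and the expectation is infinite otherwise. Let $\cG$ be the set of $F$ for which it is finite. This set is open in the Hermitian part of $\HS$, and it is the union of the closed convex sets
\[
\cG_R=\{F=F^*:\ \|F\|_2\le R,\ 1+F\ge R^{-1}\},\qquad R\ge1 .
\]

For $F\in\cG$, let $\mu_F$ be the law under which the $\zeta_j$ are independent, rotation invariant complex Gaussians with $\Ex|\zeta_j|^2=1+c_j$. By the Feldman--H\'ajek theorem, these are all the rotation invariant Gaussian measures equivalent to $\PP$. With $F^\sharp=(1+F)^{-1}-1\in\cG$, we have
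\begin{equation}\label{ent}
H(\mu_F|\PP)=\sum_j\big(c_j-\log(1+c_j)\big)=\log\Ex[e^{-Q_F}],\quad
H(\PP|\mu_F)=H(\mu_{F^\sharp}|\PP).
\end{equation}

Next we describe linear waves. Put
\[
V(y,t)=e^{-iyD^2-itD^3},\qquad A_{y,t}=V(y,t)AV(y,t)^* ,
\]
and omit $t$ when $t=0$. For elementary $A$, let
\[
\rho_A(x,y,t)=A_{y,t}(x,x)=\frac1{2\pi}\iint\hat A(k,k')\,e^{i(\xi x+\eta y-\omega t)}\,dk\,dk' ,
\]
where
\begin{equation}\label{kk}
\xi=k-k',\qquad \eta=k'^2-k^2,\qquad \omega(\xi,\eta)=k^3-k'^3 .
\end{equation}
The map $(k,k')\mapsto(\xi,\eta)$ is a bijection from $\{k\ne k'\}$ to $\{\xi\neq0\}$ with Jacobian $2|\xi|$. Write $\Delta_hf=f(\cdot+h,\cdot)-f$, and let
\[
\|f\|_\cY^2=\iint|\xi||\hat f|^2\,d\xi\,d\eta=\frac1{2\pi}\int_\R\|\Delta_hf\|_{L^2(\R^2)}^2\frac{dh}{h^2}
\]
be the norm dual to that of $\cX$. Plancherel's theorem gives the well-known identity (cf.\ \cite{Zhou,DLP})
\begin{equation}\label{iso}
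\|\rho_A(\cdot,\cdot,t)\|_\cY^2=\tfrac12\|A\|_2^2 .
\end{equation}
Thus $\Lambda A:=2\partial_x\rho_A|_{t=0}$ extends to an isomorphism from the Hermitian part of $\HS$ onto $\cX$, with
\begin{equation}\label{Lam}
\widehat{\Lambda A}(\xi,\eta)=i\sgn(\xi)\hat A(k,k'),\quad \|\Lambda A\|_\cX^2=2\|A\|_2^2,\quad \Lambda A_{0,t}=e^{tL}\Lambda A .
\end{equation}

For $F\in\cG$ we now define the distribution
\begin{equation}\label{uF}
u_F(t)=e^{tL}\Lambda F-2\,\frac{\partial^2}{\partial x^2}\log\Ex\Big[\exp\big(-\Ex[\,Q_{F_{y,t}}\,|\,\mathcal F_x\,]\big)\Big].
\end{equation}
Since $\Ex[Q_F|\mathcal F_x]=Q_{\chi_xF\chi_x}$, formula (\ref{areaf}) gives $u_F(t)=\Phi(F_{0,t})$, where
\begin{equation}\label{Phi}
\Phi(F)=\Lambda F+2\partial_x^2\log{\det}_2(1+\chi_xF_y\chi_x).
\end{equation}

Suppose that $F\in\HS$ and $\mathrm{Re}(1+F)\ge\delta>0$. For an orthogonal projection $\Pi$ put
\[
M_\Pi=\Pi(1+\Pi F\Pi)^{-1}\Pi,\qquad G_\Pi=F-FM_\Pi F=(1+F\Pi)^{-1}F .
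\]
Then $\|M_\Pi\|\le\delta^{-1}$, $FM_\Pi=G_\Pi\Pi$ and $M_\Pi F=\Pi G_\Pi$. Let $F$ be elementary and let $\Pi$ be the indicator of an interval, in the variable $s$ or $k$. If the interval is enlarged by a length $dp$ at an endpoint $p$, then
\begin{equation}\label{var}
dG_\Pi(s,s')=-G_\Pi(s,p)G_\Pi(p,s')\,dp,\quad d\log\det(1+F\Pi)=G_\Pi(p,p)\,dp .
\end{equation}
We write $M_{x,y}$ for the operator $M_{\chi_x}$ formed with $F_y$ in place of $F$.

For elementary $F\in\cG$ we have $u_F=2\partial_x^2\log\tau$ with the finite Gram determinant
\begin{equation}\label{gram}
\tau=\det(1+\chi_xF_{y,t}\chi_x)=\det\Big(\delta_{ij}+c_i\int_{-\infty}^x(V\varphi_j)\overline{(V\varphi_i)}\,ds\Big).
\end{equation}
We use the following classical facts of the dressing method \cite{ZS,PS}. The functions $u_F$ and $w=2\partial_x\partial_y\log\tau$ satisfy (\ref{KPw}). Moreover, for $f\in\cD$,
\begin{equation}\label{dress}
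\psi(x,y)=\big((1-F_yM_{x,y})V(y)f\big)(x)
\end{equation}
solves (\ref{Sch}) with $u=\Phi(F)$. Note that $\tau$ is bounded below by a positive constant. All derivatives of the entries in (\ref{gram}) are bilinear in the $V\varphi_j$ and their $x$-derivatives, and so are $O((1+|y|)^{-1})$ for bounded $t$. Hence $u_F$ and $w$ satisfy the bounds required of a regular solution.

\section{An estimate in the critical space}\label{est}
The next lemma bounds the Wiener integral in (\ref{uF}) without expanding it in powers of $F$. This is what allows $F$ to be large.

\begin{lem}\label{key}
Let $F,A,B$ be elementary, with $\mathrm{Re}(1+F)\ge\delta>0$, and put $m_{A,B}(x,y)=(A_yM_{x,y}B_y)(x,x)$. Then, with an absolute constant $C$,
\[
\|m_{A,B}\|_\cY\le C\delta^{-1}\big(1+\delta^{-1}\|F\|_2\big)^2\|A\|_2\|B\|_2 .
\]
\end{lem}

\begin{proof}
Put $a_x=A_y^*(\cdot,x)$ and $b_x=B_y(\cdot,x)$, so that $m_{A,B}=\langle M_{x,y}b_x,a_x\rangle$. It suffices to consider $h>0$. With $M=M_{x,y}$ and $M'=M_{x+h,y}$,
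\begin{equation}\label{split}
\Delta_hm_{A,B}=\tr\big(M'\,\Delta_h(b_x\otimes\bar a_x)\big)+\langle(M'-M)b_x,a_x\rangle .
\end{equation}

The operator $\Delta_h(b_x\otimes\bar a_x)$ has rank at most two. So the first term is at most $\sqrt2\,\delta^{-1}\|\Delta_h(b_x\otimes\bar a_x)\|_2$ in modulus. Let $(e_j)$ be an orthonormal basis. In the basis $(V(y)e_j)$, the entries of $b_x\otimes\bar a_x$ are
\begin{equation}\label{entries}
(V(y)Ae_i)(x)\,\overline{(V(y)B^*e_j)(x)}=\rho_{Ae_i\otimes\overline{B^*e_j}}(x,y).
\end{equation}
By (\ref{iso}), the sum of their squared $\cY$-norms is $\frac12\|A\|_2^2\|B\|_2^2$. This settles the first term.

For the second term let $\chi=\chi_{x+h}-\chi_x$. Block inversion gives
\[
M'-M=(1-MF_y)\,\chi M'\chi\,(1-F_yM).
\]
By the Cauchy--Schwarz inequality,
\[
|((1-F_yM)b_x)(s)|\le\beta(s,x,y):=|B_y(s,x)|+\delta^{-1}\|F_y(s,\cdot)\|\,\|b_x\| ,
\]
and $\beta$ does not depend on $h$. Let $\alpha$ be the same majorant with $A^*,F^*$ in place of $B,F$. Then
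\[
\frac{|\langle(M'-M)b_x,a_x\rangle|^2}{h^2}\le\delta^{-2}\Big(\frac1h\int_x^{x+h}\alpha^2ds\Big)\Big(\frac1h\int_x^{x+h}\beta^2ds\Big).
\]
By the inequalities of Cauchy--Schwarz and Hardy, the integral of this over $h>0$, $x$ and $y$ is at most $4\delta^{-2}\|\alpha\|_{L^4(\R^3)}^2\|\beta\|_{L^4(\R^3)}^2$.

Finally we use the Strichartz estimates
\[
\|B_y(s,x)\|_{L^4(\R^3)}\le C\|B\|_2,\qquad \|V(y)f\|_{L^8_yL^4_x}\le C\|f\| ,
\]
which follow from the dispersive bounds for $e^{iy(\partial_s^2-\partial_x^2)}$ and $e^{iy\partial_x^2}$ (see \cite{KT}). Since $\|b_x\|^2=\sum_j|(V(y)B^*e_j)(x)|^2$, Minkowski's inequality bounds the $L^8_yL^4_x$ norm of $\|b_x\|$ by $C\|B\|_2$. Likewise the $L^8_yL^4_s$ norm of $\|F_y(s,\cdot)\|$ is at most $C\|F\|_2$. Hence $\|\beta\|_{L^4}\le C(1+\delta^{-1}\|F\|_2)\|B\|_2$, and similarly for $\alpha$.
\end{proof}

\begin{thm}\label{thmA}
The map $\Phi:\cG\to\cX$ is real analytic, with $d\Phi_0=\Lambda$. It is bounded and Lipschitz on each $\cG_R$. For every $F\in\cG$, $u_F$ is a global solution. It belongs to $L^2_{\rm loc}(\R^3)$ and satisfies (\ref{KP}) in the sense of distributions.
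\end{thm}

\begin{proof}
The formula $\log\det_2(1+A)=-\int_0^1r\tr\big(A^2(1+rA)^{-1}\big)dr$ extends $\Phi$ to the open set of $F\in\HS$ with $\mathrm{Re}(1+F)\ge\delta$ for some $\delta>0$. The extension is holomorphic when paired with any Schwartz function, and its derivative at $0$ is $\Lambda$. For elementary $F$, (\ref{var}) gives $\Phi(F)=\Lambda F-2\partial_xm_{F,F}$. So Lemma \ref{key} bounds $\Phi(F)$ in the complexification of $\cX$, in terms of $\delta$ and $\|F\|_2$. By weak compactness the bound extends to all $F$. Being locally bounded and weakly holomorphic, $\Phi$ is holomorphic, and Cauchy's estimates give the Lipschitz bound on $\cG_R$.

Take elementary $F_n\to F$ in $\cG_R$. The $u_{F_n}$ are regular solutions. They converge to $u_F$ in $\cX$ uniformly in $t\in\R$, because $\cG_R$ is invariant under unitary conjugation. It remains to show that a subsequence converges in $L^2_{\rm loc}(\R^3)$.

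For a cube $K\subset\R^3$ and elementary $A$ we have
\begin{equation}\label{smooth}
\|\partial_x\rho_A\|_{L^2(K)}\le C_K\|A\|_2 .
\end{equation}
To see this, apply Plancherel's theorem in $(x,y)$ to the part of $\hat A$ with $|\xi|\le1$, in $(x,t)$ to the part with $|\xi|>1$ and $|k+k'|\ge|\xi|/2$, and in $(y,t)$ to the rest. The changes of variables (\ref{kk}) have bounded multiplicity. Their Jacobians are $2|\xi|$, $3|\xi||k+k'|$ and $6|\xi kk'|$, and each is at least $\xi^2$ on its region.

For elementary $F\in\cG_R$ put $v=\partial_x\log\tau$, so that $u_F=2v_x$. By (\ref{var}),
\[
v_x+v^2=q:=\partial_x\rho_F-\tr\big(M\,\partial_x(b_x\otimes\bar b_x)\big),
\]
where now $b_x=F_{y,t}(\cdot,x)$ and $M=M_{\chi_x}$ is formed with $F_{y,t}$. Along $F_n$ the operators $M$ converge uniformly in norm. Applying (\ref{smooth}) to $\rho_F$ and to the entries (\ref{entries}), we see that $q_n$ converges in $L^2_{\rm loc}(\R^3)$. Multiply the last equation by $v^2\theta^4$, with $\theta\in C_c^\infty(\R)$ real, and integrate by parts in $x$. Young's inequality gives
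\begin{equation}\label{ric}
\int(v^4+v_x^2)\theta^4\,dx\le C_\theta\Big(1+\int q^2\theta^4\,dx\Big).
\end{equation}
Pass to a subsequence such that, for almost every $(y,t)$, $q_n$ converges in $L^2_{\rm loc}(\R)$ and $\partial_xv_n$ converges in $\dot H^{-1/2}(\R)$. For such $(y,t)$, the sequence $v_n$ is bounded in $H^1_{\rm loc}(\R)$ by (\ref{ric}). Hence $\partial_xv_n=q_n-v_n^2$ is precompact, and so convergent, in $L^2_{\rm loc}(\R)$. By (\ref{ric}) and Vitali's theorem, it converges in $L^2_{\rm loc}(\R^3)$.
\end{proof}

\section{Parameterization of the initial values}\label{param}
We now determine the range of $\Phi$. The algebra is that of triangular factorization, due to Gohberg and Krein \cite{GK} and applied to (\ref{Sch}) in \cite{Man,Zhou}. The estimates for the direct problem will be deduced from Lemma \ref{key}.

Let $N$ be a positive multiple of $X+2yD$ or of $\pm D$. It is unitarily equivalent to $X$. We call $K\in\HS$ {\em $N$-triangular} if its kernel in that representation vanishes for $s<s'$. Let $\cT_N$ be the orthogonal projection of $\HS$ onto such operators. An $N$-triangular $K$ is a Volterra operator, so $1+K$ is invertible and $(1+K)^{-1}-1$ is $N$-triangular.

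\begin{lem}\label{fact}
For $F\in\cG$ there is a unique $W=W^N(F)$ such that $W-1$ is $N$-triangular and $W(1+F)W^*=1$. In the norm $\|\cdot\|_2$, it is Lipschitz in $F\in\cG_R$, uniformly in $N$, and continuous in $N$ for strong resolvent convergence.
\end{lem}

\begin{proof}
Write $W=1+K$ and $\cT=\cT_N$. The condition is equivalent to $\cT(K+KF+F)=0$. Indeed, it implies that $W(1+F)-1=(W^*)^{-1}-1$ is $(-N)$-triangular. Conversely, if $W(1+F)-1$ is $(-N)$-triangular, then so is the Hermitian operator $W(1+F)W^*-1$, which must vanish. Let $\mathcal R_F$ be right multiplication by $F$. We obtain
\[
K=-(1+\cT\mathcal R_F\cT)^{-1}\cT F,\qquad 1+\cT\mathcal R_F\cT\ge R^{-1}.
\]
It remains to note that $\cT_N$ is strongly continuous in $N$. This holds because $\cT_N$ is the spectral projection on $(0,\infty)$ of the generator of the group $K\mapsto e^{irN}Ke^{-irN}$ on $\HS$, and $0$ is not an eigenvalue of this generator.
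\end{proof}

Put $W_y=W^{X+2yD}(F)$ and $W_{\pm\infty}=W^{\pm D}(F)$. Since $(X+2yD)/(2|y|)\to\pm D$ on the core $\cD$, the map $y\mapsto W_y$ is continuous on $[-\infty,\infty]$. Since $V(y)^*XV(y)=X+2yD$, we have $V(y)W_yV(y)^*=W^X(F_y)$. For elementary $F$, the kernel $K(x,s)=-(F_yM_{x,y})(x,s)$ satisfies $K+KF_y+F_y=0$ for $s<x$. So the function (\ref{dress}) is $\psi=V(y)W_yf$.

For real $u\in L^1_yL^\infty_x$, the scattering operator $S(u)$ of (\ref{Sch}) is the value at $y=+\infty$ of the unitary solution of
\begin{equation}\label{ode}
U'(y)=iV(y)^*u(\cdot,y)V(y)\,U(y)
\end{equation}
with $U(-\infty)=1$. For an interval $I$, we write $u1_I$ for $u(x,y)1_I(y)$.

\begin{prop}\label{direct}
The map $S$ extends from $\cX\cap L^1_yL^\infty_x$ to a map from $\cX$ to the unitary operators in $1+\HS$, which is Lipschitz on bounded sets. For $F\in\cG$,
\begin{equation}\label{SW}
S\big(\Phi(F)1_{(y',y)}\big)=W_yW_{y'}^{-1},\qquad-\infty\le y'<y\le\infty .
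\end{equation}
\end{prop}

\begin{proof}
Let $F$ be elementary, $f,g\in\cD$, and $y',y$ finite. Since (\ref{dress}) solves (\ref{Sch}),
\begin{equation}\label{weak}
\langle(W_y-W_{y'})f,g\rangle=i\iint\Phi(F)1_{(y',y)}\,z,\qquad z(\cdot,r)=(V(r)W_rf)\,\overline{V(r)g}.
\end{equation}
Here $z=\rho_B-m_{F,B}$ with $B=f\otimes\bar g$.

Now let $F\in\cG$ be such that $\Phi(F)\in L^1_yL^\infty_x$, and take elementary $F_n\to F$. The functions $z_n$ converge to $z$ in $L^\infty_yL^1_x$ by Lemma \ref{fact}, and they are bounded in $\cY$ by Lemma \ref{key}. So they converge weakly in $\cY$, while $\Phi(F_n)\to\Phi(F)$ in $\cX$. The duality pairing of the limits equals their integral, as one sees by mollifying in $x$. Thus (\ref{weak}) holds for $F$. This means that $W_y$ solves (\ref{ode}), and so $S(\Phi(F))=W_\infty W_{-\infty}^{-1}$.

By Theorem \ref{thmA} and the inverse function theorem, $\Phi$ has a Lipschitz inverse near $0$. Hence $S$ is Lipschitz on $\{u\in L^1_yL^\infty_x:\|u\|_\cX\le\varepsilon\}$ for some $\varepsilon>0$. Given $u,u'\in\cX\cap L^1_yL^\infty_x$, divide the $y$-axis into $n\le1+\varepsilon^{-2}(\|u\|_\cX^2+\|u'\|_\cX^2)$ intervals $I_j$ on which both have norm at most $\varepsilon$. As $S(u)$ is the ordered product of the unitary operators $S(u1_{I_j})$, we get
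\[
\|S(u)-S(u')\|_2\le C\sqrt n\,\|u-u'\|_\cX .
\]
So $S$ extends by density. Formula (\ref{SW}) holds by (\ref{weak}) for elementary $F$ and finite $y',y$, and then in general by continuity.
\end{proof}

Let $P_k=1_{(-\infty,k)}(D)$. A unitary $S\in1+\HS$ has a {\em total reflection} if $P_kSf=0$ for some $k\in\R$ and some $f=P_kf\ne0$. In words, a wave with momenta below $k$ is scattered entirely into momenta above $k$. Let $\Sigma$ be the set of unitary $S\in1+\HS$ without total reflection. Put $\cN=\{u\in\cX:S(u)\in\Sigma\}$, and let $\cU$ be the connected component of $0$ in $\cN$.

\begin{thm}\label{thmB}
The set $\cU$ is open, $\Phi$ is a real analytic diffeomorphism of $\cG$ onto $\cU$, and $S$ is a homeomorphism of $\cU$ onto $\Sigma$.
\end{thm}

\begin{proof}
For unitary $S\in1+\HS$, the operator $T_k=1+P_k(S-1)P_k$ is norm continuous in $k\in[-\infty,\infty]$. By the Fredholm alternative, $S\in\Sigma$ if and only if all $T_k$ are invertible, and then $\kappa(S):=\sup_k\|T_k^{-1}\|<\infty$. For unitary $S'\in1+\HS$ it follows that
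\begin{equation}\label{margin}
\|S'-S\|<\kappa(S)^{-1}\ \Longrightarrow\ S'\in\Sigma .
\end{equation}
So $\cN$ and $\cU$ are open.

Let $S\in\Sigma$. We look for a factorization $S=W_+W_-^{-1}$ in which $W_\pm-1$ is $(\pm D)$-triangular. With $W_-=1+K$, this requirement reads, column by column,
\[
\hat K(\cdot,k)=-T_k^{-1}P_k\,\widehat{(S-1)}(\cdot,k).
\]
So the factorization exists, is unique, and is locally Lipschitz in $S$. Since $S$ is unitary, $W_+^*W_+=W_-^*W_-$. Put $\Psi(S)=(W_-^*W_-)^{-1}-1\in\cG$. Lemma \ref{fact} gives $W_\pm=W^{\pm D}(\Psi(S))$, and so $S(\Phi(\Psi(S)))=S$ by (\ref{SW}).

Conversely, let $F\in\cG$. By (\ref{SW}) and triangularity,
\[
P_kS(\Phi(F))P_k=(P_kW_\infty P_k)(P_kW_{-\infty}^{-1}P_k),
\]
which is invertible on the range of $P_k$. Thus $S(\Phi(F))\in\Sigma$ and $\Psi(S(\Phi(F)))=F$. We have shown that $S\circ\Phi:\cG\to\Sigma$ is a homeomorphism with inverse $\Psi$.

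Consequently $\Phi(\cG)=\{u\in\cN:u=\Phi(\Psi(S(u)))\}$. This set is closed in $\cN$, connected, and contains $0$. Since $\Phi$ has the locally Lipschitz left inverse $\Psi\circ S$, the derivative $d\Phi_F$ is bounded below, locally uniformly in $F$. It is onto at $F=0$, and hence at every $F$, by the method of continuity along the segment from $0$ to $F$. So $\Phi$ is a local analytic diffeomorphism. Its range is therefore open, and equals $\cU$.
\end{proof}

\begin{rem}
The set $\cU$ contains every $u\in\cX\cap L^1_yL^\infty_x$ with
\[
\int_\R\big(\sup_xu-\inf_xu\big)\,dy<\pi ,
\]
however large $\|u\|_\cX$ is. Indeed, subtracting from $u(\cdot,y)$ the midpoint of its range changes $S(u)$ only by a phase. A unit vector $f$ then travels a distance less than $\pi/2$ on the unit sphere under (\ref{ode}), so $\langle S(u)f,f\rangle\ne0$. The same holds for $ru$, $0\le r\le1$.
\end{rem}

\begin{prop}\label{evol}
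For every solution $u$, the operator $V(0,t)^*S(u(t))V(0,t)$ is independent of $t$. If $u(t_0)\in\cU$ for some $t_0$, then $u=u_F$ for a unique $F\in\cG$.
\end{prop}

\begin{proof}
For the first assertion we may assume that $u$ is regular, since $S$ is continuous. Equations (\ref{KPw}) say that $\partial_y-i(\partial_x^2+u)$ commutes with $\partial_t-J$, where
\[
J(y)=\partial_x^3+\tfrac32u\partial_x+\tfrac34(u_x-iw)
\]
is skew-symmetric. The propagator $U(y,y')$ of (\ref{Sch}) preserves $H^\infty(\R)$, and on that space it therefore satisfies $\partial_tU=J(y)U-UJ(y')$. For $f,g\in\cD$ we obtain
\[
\partial_t\langle S(u1_{(y',y)})f,g\rangle=-\langle UV(y')f,J(y)V(y)g\rangle-\langle UJ(y')V(y')f,V(y)g\rangle .
\]
As $|y|\to\infty$, $J(y)-\partial_x^3$ tends to $0$ as an operator from $H^1$ to $L^2$, locally uniformly in $t$. Integrating in $t$ and letting $y,-y'\to\infty$, we find
\[
\partial_t\langle S(u)f,g\rangle=-\langle S(u)f,\partial_x^3g\rangle-\langle S(u)\partial_x^3f,g\rangle .
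\]
Since $V(0,t)=e^{t\partial_x^3}$, the first assertion follows.

The operator $V(0,t)$ commutes with $P_k$. So if $u(t_0)\in\cU$, then $u(t)$ stays in $\cN$, and hence in $\cU$. By Theorem \ref{thmB} there is a unique $F$ with $u_F(t_0)=u(t_0)$. Then $S(u(t))=S(u_F(t))$ for all $t$, and $S$ is injective on $\cU$.
\end{proof}

\section{Conditional covariances and relative entropy}\label{partial}
In this section all kernels are taken in the Fourier variable, and we drop the hats. For $F\in\cG$, define a Hermitian operator $\Gamma(F)$ by
\begin{equation}\label{Gam}
\Gamma(F)(a,b)=G_{[a,b]}(a,b)=F(a,b)-\langle M_{[a,b]}F(\cdot,b),F(\cdot,a)\rangle,\qquad a<b,
\end{equation}
where the subscript stands for $\Pi=1_{[a,b]}(D)$. In probabilistic terms, this is the covariance under $\mu_F$ of the Fourier modes $a$ and $b$ of $dZ$, conditioned on the modes between them.

The next theorem is a continuous form of the parameterization of positive matrices by Schur parameters \cite{Con}. Closely related results occur in the theory of Krein systems \cite{Den} and in Nizhnik's inverse scattering theory for the nonstationary Dirac system \cite{Niz}. We give a direct proof of the form we need.

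\begin{thm}\label{thmC}
The map $\Gamma$ is a real analytic diffeomorphism of $\cG$ onto the Hermitian part of $\HS$, and
\begin{equation}\label{sum}
\|\Gamma(F)\|_2^2=2H(\mu_F|\PP).
\end{equation}
\end{thm}

\begin{proof}
The last term in (\ref{Gam}) is bounded by $\|M_{[a,b]}\|\,\|F(\cdot,a)\|\,\|F(\cdot,b)\|$, and $M_\Pi$ is analytic in $F$ uniformly in $\Pi$. So $\Gamma$ is analytic with values in $\HS$, and $d\Gamma_0$ is the identity.

For elementary $F$, (\ref{var}) gives $\partial_aG_{[a,b]}(b,b)=|\Gamma(F)(a,b)|^2$, and hence
\[
\partial_b\log\det(1+F1_{[a,b]})=G_{[a,b]}(b,b)=F(b,b)-\int_a^b|\Gamma(F)(s,b)|^2ds .
\]
Let $a\to-\infty$ and integrate in $b$. This yields $\log\det(1+F)=\tr F-\frac12\|\Gamma(F)\|_2^2$, and (\ref{sum}) follows from (\ref{ent}) and continuity.

Next we show that, for Hermitian $A$,
\begin{equation}\label{low}
\|A\|_2\le C_R\|d\Gamma_F(A)\|_2,\qquad F\in\cG_R .
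\end{equation}
With $A'=d\Gamma_F(A)$ and $M=M_{[a,b]}$, we have $A'(a,b)=((1-FM)A(1-MF))(a,b)$. The functions $(FM)(a,\cdot)$ and $(MF)(\cdot,b)$ are supported in $[a,b]$. Their norms are at most $r(a)$ and $r(b)$, where $r(k)=R\|F(\cdot,k)\|$ and $\|r\|_{L^2}\le R^2$. Put $p(b)=\iint_{s<s'<b}|A(s,s')|^2$. Then
\[
|A(a,b)|\le Y(a,b)+r(a)\Big(\int_a^b|A(s,b)|^2ds\Big)^{1/2},
\]
where
\[
Y(a,b)=|A'(a,b)|+r(b)\Big(\int_a^b|A(a,s)|^2ds\Big)^{1/2}+r(a)r(b)\sqrt{2p(b)} .
\]
Gronwall's inequality in $a$ gives
\[
p'(b)\le2e^{2R^4}\int_{-\infty}^bY(a,b)^2da\le C_R\Big(\int_{-\infty}^b|A'(a,b)|^2da+r(b)^2p(b)\Big),
\]
and Gronwall's inequality in $b$ gives (\ref{low}). By the method of continuity, $d\Gamma_F$ is invertible for every $F\in\cG$.

By (\ref{sum}) and (\ref{ent}), the preimage of a bounded set lies in some $\cG_R$. A partial lift of a line segment therefore stays in the complete set $\cG_R$, and has bounded speed by (\ref{low}). So it extends to the whole segment. A local homeomorphism from a connected open set to a Banach space which lifts all segments is a homeomorphism onto that space \cite{Pla}. This completes the proof.
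\end{proof}

Since $F^\sharp=-(1+F)^{-1}F$, we also have
\begin{equation}\label{compl}
G_{1-\Pi}(F)=(1+F-F\Pi)^{-1}F=-(1+F^\sharp\Pi)^{-1}F^\sharp=-G_\Pi(F^\sharp).
\end{equation}
So conditioning on the modes outside $[a,b]$ produces the kernel $-\Gamma(F^\sharp)$.

\section{A realization of all scattering solutions}\label{real}
We can now prove the main result.

\begin{thm}\label{thmD}
\begin{enumerate}
\item[(i)] For every $F\in\cG$, the solution $u_F$ of (\ref{uF}) scatters in both time directions, with
\[
u_+=\Lambda\Gamma(F),\qquad u_-=-\Lambda\Gamma(F^\sharp),
\]
and
\begin{equation}\label{planch}
\|u_+\|_\cX^2=4H(\mu_F|\PP)=4\log\Ex[e^{-Q_F}],\qquad\|u_-\|_\cX^2=4H(\PP|\mu_F).
\end{equation}
\item[(ii)] The maps $F\mapsto u_+$ and $F\mapsto u_-$ are real analytic diffeomorphisms of $\cG$ onto $\cX$.
\item[(iii)] Every solution on a half-line which scatters at its infinite end coincides with $u_F$ for a unique $F\in\cG$.
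\end{enumerate}
\end{thm}

\begin{proof}
Given the formulas for $u_\pm$, both (\ref{planch}) and (ii) follow from (\ref{ent}), (\ref{Lam}) and Theorem \ref{thmC}. By the Lipschitz bound of Theorem \ref{thmA}, it suffices to prove (\ref{scat}) for elementary $F=\sum_{j\le d}c_j\varphi_j\otimes\bar\varphi_j$.

Write $G_\Pi=\sum_{i,j}g_{ij}(\Pi)\,\varphi_i\otimes\bar\varphi_j$. The coefficients $g_{ij}$ are bounded, and continuous for strong convergence of $\Pi$. By (\ref{var}),
\[
\partial_x\log\tau=\sum_{i,j}g_{ij}(\Pi_{x,y,t})\,\rho_{\varphi_i\otimes\bar\varphi_j},\qquad
\Pi_{x,y,t}=V^*\chi_xV=1_{(-\infty,x)}(X+2yD+3tD^2).
\]
Fix one term and denote it by $gz$. Here $z(t)=e^{tL}z(0)$ is a linear wave, and $g=g_{ij}(\Pi_{x,y,t})$.

{\em Step 1: the limit of $g$.} Suppose $t\to\pm\infty$ and $(x,y)/t\to(\alpha,\beta)$. Then
\[
|t|^{-1}(X+2yD+3tD^2-x)\to\pm(3D^2+2\beta D-\alpha)
\]
on the core $\cD$, and hence in the strong resolvent sense. The limit has no eigenvalue. So $\Pi_{x,y,t}$ converges strongly to $1_E(D)$, where $E=\{l:\pm(3l^2+2\beta l-\alpha)<0\}$. It follows that $g(t\alpha,t\beta,t)$ converges locally uniformly to the bounded continuous function $g^\pm(\alpha,\beta)=g_{ij}(1_E(D))$.

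{\em Step 2: asymptotic velocity.} For $f\in L^2(\R^2)$ we claim that
\begin{equation}\label{vel}
\big\|g(\cdot,\cdot,t)\,e^{tL}f-e^{tL}g^\pm(\nabla\omega)f\big\|_{L^2}\to0\qquad(t\to\pm\infty),
\end{equation}
where $g^\pm(\nabla\omega)$ is a Fourier multiplier. For $p\in\R^2$, the Fourier transform of $e^{-tL}e^{ip\cdot(x,y)/t}e^{tL}f$ at $\nu\in\R^2$ is $e^{it(\omega(\nu)-\omega(\nu-p/t))}\hat f(\nu-p/t)$. This tends to $e^{ip\cdot\nabla\omega}\hat f$ in $L^2$. By Fourier inversion and uniform approximation, $e^{-tL}\theta((x,y)/t)e^{tL}\to\theta(\nabla\omega)$ strongly for all $\theta\in C_c(\R^2)$. Choose $\theta$ so that $(1-\theta(\nabla\omega))f$ is small, and apply this to $\theta$ and to $\theta g^\pm$. Together with Step 1, this gives (\ref{vel}).

{\em Step 3: convergence in $\cY$.} We have
\[
\Delta_h(gz)=g\,\Delta_hz+z(\cdot+h)\,\Delta_hg .
\]
Put $z^\pm(t)=e^{tL}g^\pm(\nabla\omega)z(0)$. For each $h$, (\ref{vel}) with $f=\Delta_hz(0)$ shows that $\|g\Delta_hz-\Delta_hz^\pm\|_{L^2}\to0$. This norm is at most $C\|\Delta_hz(0)\|_{L^2}$. By (\ref{iso}) and dominated convergence, it tends to $0$ in $L^2(dh/h^2)$.

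For the other term put $n=\sum_j|V(y,t)\varphi_j|^2$ and $n^*(y,t)=\sup_xn$. Then $|z|\le n$ and $\int n\,dx=d$. By (\ref{var}) we have $|\partial_xg|\le Cn$, and so $|\Delta_hg|\le C\min(1,|h|n^*)$. Therefore
\[
\int\|z(\cdot+h)\Delta_hg\|_{L^2}^2\frac{dh}{h^2}\le C\iint n^*n^2\,dx\,dy\le C\int(n^*)^2dy .
\]
Van der Corput's lemma for the phase $kx-k^2y-k^3t$ gives $n^*\le C|t|^{-2/3}$ for all $y$. Since the $\hat\varphi_j$ have compact support, it also gives $n^*\le C|y|^{-1}$ for $|y|\ge C_0|t|$, if $C_0$ is large. So the last integral is $O(|t|^{-1/3})$. We conclude that $\|gz-z^\pm\|_\cY\to0$.

{\em Step 4: identification of the limit.} In the variables (\ref{kk}),
\[
\nabla\omega=\big(-3kk',\,-\tfrac32(k+k')\big).
\]
At $(\alpha,\beta)=\nabla\omega$ we thus have $3l^2+2\beta l-\alpha=3(l-k)(l-k')$. So $E$ is the interval between $k$ and $k'$ for $t\to+\infty$, and its exterior for $t\to-\infty$. Sum over $i,j$ and apply $2\partial_x$. We obtain (\ref{scat}) with $u_\pm=\Lambda A_\pm$, where $\hat A_\pm(k,k')=\hat G_{1_E(D)}(k,k')$. By (\ref{Gam}) and (\ref{compl}), $A_+=\Gamma(F)$ and $A_-=-\Gamma(F^\sharp)$. This proves (i) and (ii).

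To prove (iii), let $u$ scatter to $u_+$ as $t\to+\infty$; the other direction is the same. By (ii) there is a unique $F$ such that $u_F$ scatters to $u_+$. Then $\|u(t)-u_F(t)\|_\cX\to0$, and both curves are bounded for large $t$. The number $\|S(u(t))-S(u_F(t))\|_2$ tends to $0$ by Proposition \ref{direct}, and it is constant by Proposition \ref{evol}. So it vanishes. The number $\kappa(S(u_F(t)))$ is constant as well. By Proposition \ref{direct} and (\ref{margin}), the segment from $u_F(t)$ to $u(t)$ therefore lies in $\cN$ for large $t$. Hence $u(t)\in\cU$, and $u(t)=u_F(t)$ by Theorem \ref{thmB}. Proposition \ref{evol} extends this equality to the whole half-line.
\end{proof}

In particular, a global solution scatters forward in time if and only if it scatters backward, and this happens exactly when $u(0)\in\cU$. The wave operators $u_\pm\mapsto u(0)$ are diffeomorphisms of $\cX$ onto $\cU$. Up to a sign, the scattering operator is conjugate to the inversion $1+F\mapsto(1+F)^{-1}$ of the covariance.

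To state the sharp bound, put $\phi(s)=e^s-1-s$, and define $\Theta:[0,\infty)\to[0,\infty)$ by $\Theta(\phi(-s))=\phi(s)$ for $s\ge0$. Then $\Theta(r)\sim r$ as $r\to0$, and $\Theta(r)\sim e^{1+r}$ as $r\to\infty$.

\begin{cor}\label{corE}
The scattering operator $u_-\mapsto u_+$ of the KP-I equation is a real analytic diffeomorphism of $\cX$, and
\[
\tfrac14\|u_\pm\|_\cX^2\le\Theta\big(\tfrac14\|u_\mp\|_\cX^2\big).
\]
For either choice of sign, equality is attained for every value of $\|u_\mp\|_\cX$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thmD}. Write $1+c_j=e^{s_j}$. By (\ref{planch}), $\frac14\|u_\pm\|_\cX^2=\sum_j\phi(\pm s_j)$. Since $\Theta'(\phi(-s))=e^s$ for $s>0$, the function $\Theta$ is convex, with $\Theta(0)=0$ and $\Theta(r)\ge r$. So it is superadditive, and $\phi(s)\le\Theta(\phi(-s))$ for all real $s$. Summing over $j$ gives the inequalities. Equality holds when $F$ has rank one and $\pm F\ge0$.
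\end{proof}

\begin{rem}\label{levy}
The kernel $F(s,s')=i\lambda\sgn(s-s')$ on $[0,1]^2$ gives a multiple of L\'evy's area,
\[
Q_F=-\lambda\int_0^1(Z^2\,dZ^1-Z^1\,dZ^2).
\]
Its nonzero eigenvalues are $2\lambda/((2j+1)\pi)$, $j\in\mathbf Z$, so $F\in\cG$ exactly when $|\lambda|<\pi/2$. L\'evy's formula reads $\Ex[e^{-Q_F}]=1/\cos\lambda$. By (\ref{ent}), the sum of the two entropies is $\sum_jc_j^2/(1+c_j)=\lambda\tan\lambda$. The corresponding solution therefore satisfies
\[
\|u_+\|_\cX^2=-4\log\cos\lambda,\qquad\|u_-\|_\cX^2=4(\lambda\tan\lambda+\log\cos\lambda).
\]
\end{rem}

\end{document}
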